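# Uniformization of log canonical pairs by bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every bounded symmetric domain $\Omega$ we characterize algebraically the Baily–Borel compactifications of all finite-volume quotients of $\Omega$. In particular, a log canonical pair with standard coefficients and ample log canonical divisor attains equality in the Miyaoka–Yau inequality exactly when it compactifies a ball quotient. It carries a slope zero tensor exactly when it compactifies a quotient of a tube domain. The main tool is a Chern–Weil inequality for the singular Kähler–Einstein metric.

## 1. Introduction

Siegel asked how to decide whether an algebraic variety can be uniformized by automorphic functions. For compact smooth quotients of bounded symmetric domains, answers were given by Yau [Y1], Simpson [Sp], and Catanese and Di Scala [CD1, CD2]. The classical modular varieties of Hilbert, Siegel and Picard are not compact, and their Baily–Borel compactifications are log canonical but not klt. We give a criterion that covers every domain and every lattice.

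### 1.1. Setting

Throughout, $X$ is a normal complex projective variety of dimension $n\ge2$, and
$$\Delta=\sum(1-1/m_i)\Delta_i,\qquad m_i\in\{2,3,\dots,\infty\}.$$
We assume that **$(X,\Delta)$ is log canonical and $L=K_X+\Delta$ is ample**. The case $\Delta=0$ is allowed.

We say that $(X,\Delta)$ is *uniformized by $\Omega$* if there is a lattice $\Gamma\subset\operatorname{Aut}\Omega$ such that $X$ is the minimal (Baily–Borel–Mok) compactification of $\Omega/\Gamma$, and $\Delta$ is the orbifold branch divisor plus the reduced divisorial part of the boundary. Every such pair satisfies the standing assumptions (§2.4).

Let $X^\circ$ be the simple normal crossing (snc) locus of the pair. Its complement has codimension at least two. Put $U=X^\circ\setminus\operatorname{Supp}\Delta$. If locally $\Delta_i=\{x_i=0\}$, an orbifold chart of $X^\circ$ is given by $x_i=z_i^{m_i}$ for $m_i<\infty$, and $x_i=z_i$ for the other coordinates. Let $T$ be the orbifold vector bundle generated by $z_i\partial_{z_i}$ for $m_i=\infty$ and by the remaining $\partial_{z_i}$.

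A *slope zero tensor* is a nonzero section over $X^\circ$ of $S^{mn}T^*\otimes(\det T)^{m}$, for some $m>0$.

Let $\Omega$ be an $n$-dimensional bounded symmetric domain. Let $V=T_0\Omega$, and let $K\subset U(V)$ be the identity component of the isotropy group, with Lie algebra $\mathfrak k$. Let $\sigma_\Omega\in\operatorname{End}(\operatorname{End}V)$ be the projection onto $\mathfrak k_{\mathbb C}$ that is orthogonal for the trace form.

An *$\Omega$-tensor* is a section of $\operatorname{End}(\operatorname{End}T)$ over $X^\circ$ whose value at some point $x\in U$ corresponds to $\sigma_\Omega$ under a linear isomorphism $T_x\cong V$. This is a variant of the curvature-type tensors of [CD2].

Finally, let $\check\Omega$ be the compact dual and put
$$\gamma(\Omega)=\frac{c_2c_1^{n-2}[\check\Omega]}{c_1^n[\check\Omega]}.$$
The orbifold Chern number $c_2(X,\Delta)\cdot L^{n-2}$ is recalled in §2.3.

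### 1.2. Results

**Theorem A.** *Let $\Omega$ be any bounded symmetric domain of dimension $n$.*

1. *If $(X,\Delta)$ has an $\Omega$-tensor, then $c_2(X,\Delta)\cdot L^{n-2}\ge\gamma(\Omega)L^n$.*
2. *$(X,\Delta)$ is uniformized by $\Omega$ if and only if it has an $\Omega$-tensor and equality holds.*
3. *If no factor of $\Omega$ is a ball of dimension at least two, then the existence of an $\Omega$-tensor already implies equality.*

For the ball, $\sigma_\Omega$ is the identity, so every pair has an $\Omega$-tensor. This gives the following special case.

**Theorem B.** *One has*
$$2(n+1)\,c_2(X,\Delta)\cdot L^{n-2}\ge nL^n,$$
*with equality if and only if $(X,\Delta)$ is uniformized by the ball $\mathbb B^n$.*

**Theorem C.** *$(X,\Delta)$ is uniformized by a bounded symmetric domain of tube type if and only if it has a slope zero tensor.*

No condition is imposed on the tensors along $X\setminus X^\circ$. The theorems follow from three properties of the singular Kähler–Einstein metric $\omega$ on $U$, normalized by $\operatorname{Ric}\omega=-\omega$. Let $R$ be its curvature.

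**Theorem D.**

1. *Every section of $T^{\otimes p}\otimes T^{*\otimes p}$ over $X^\circ$ is parallel on $U$.*
2. *The curvature is square integrable, and*
$$\frac1{(2\pi)^n}\int_U|R|^2\omega^n\le nL^n+n(n-1)\big(2c_2(X,\Delta)\cdot L^{n-2}-L^n\big).$$
3. *If $\omega$ is locally holomorphically isometric to $\Omega$, then $(X,\Delta)$ is uniformized by $\Omega$.*

### 1.3. Previous results

The inequality in Theorem B is known, by Guenancia and Taji [GT]. Its equality case was known in the following situations:

- smooth $X$ with $\Delta=0$ [Y1];
- log canonical surfaces [KNS];
- klt varieties, by Greb, Kebekus, Peternell and Taji [GKPT];
- klt pairs, by Claudon, Graf and Guenancia [CGG];
- isolated log canonical singularities admitting a log resolution with all discrepancies equal to $-1$, by Cadorel [Ca].

Cadorel left open whether log canonicity alone suffices, and showed that it cannot be dropped. Theorem B answers his question.

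There are also criteria stated on smooth compactifications, such as [TY, Y2, De, CCP]. Those of [De, CCP] assume a smooth boundary, polystability, and a Chern class equality for an ample class on the compactification. We return to [Y2] in §8.

Theorem C for smooth $X$ and $\Delta=0$ is the theorem of [CD1]. Uniformization by general domains was extended to klt varieties, klt pairs and compact orbifolds by Patel, Graf–Patel, Catanese, and Catanese–Franciosi; see [GP1, GP2, CF] and their references. These results concern cocompact groups. The new content of Theorems A–C is the general non-klt case, which corresponds to quotients with cusps.

Theorem D(1) for klt varieties is in [GP1], following [GGK]. We prove it with the approximation method of Enoki and Guenancia [Gu]. That method controls the Einstein equation only in $L^1$, whereas Chern–Weil theory needs $L^2$ control. Section 5 bridges this gap by a gauge comparison.

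For D(3) the main issue is completeness, which we deduce from Oka's lemma applied to the developing map. Fu and Song [FS] have recently studied the metric completion of Kähler–Einstein metrics on log canonical pairs. They extend Song's description of the non-klt locus as lying at infinite distance. Our argument does not use their work.

## 2. Preliminaries

### 2.1. Conventions

Write $dd^c=i\partial\bar\partial$. For a Kähler form $\xi$, put $\Box v=\operatorname{tr}_\xi dd^cv$. For a Hermitian holomorphic bundle $(E,h)$, let $\Theta(h)$ be $i$ times its Chern curvature, and let $\mathcal K_h=\operatorname{tr}_\xi\Theta(h)$. On a compact manifold,
$$\int\big(|\Theta(h)|^2-|\mathcal K_h|^2\big)\xi^n=4\pi^2n(n-1)\,(2c_2(E)-c_1(E)^2)\cdot[\xi]^{n-2}.\tag{2.1}$$
For a holomorphic section $\tau$, the Bochner formula and Cauchy–Schwarz give
$$\Box\log(1+|\tau|^2)\ge\frac{|\nabla\tau|^2}{(1+|\tau|^2)^2}-\frac{\langle\mathcal K_h\tau,\tau\rangle}{1+|\tau|^2}.\tag{2.2}$$

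For an effective $\mathbb Q$-divisor $F$, let $|s_F|<1$ be the norm of its canonical section in a smooth metric with curvature $\Theta_F$.

Let $\sum D_i$ be an snc divisor on a compact Kähler orbifold with Kähler form $\omega_0$. For small $c>0$, the form
$$\omega_0-dd^c\sum\log\log^2(c|s_{D_i}|^2)$$
is a *Poincaré metric* on the complement. It is complete, of finite volume, and of bounded geometry in quasi-coordinates. Integrals of its powers against smooth closed forms equal the corresponding intersection numbers of $[\omega_0]$.

We use the following existence theorem [CY, Ko, TY]. If $\omega_P$ is such a metric and $f$ is bounded with all derivatives in quasi-coordinates, then
$$(\omega_P+dd^cw)^n=e^{w+f}\omega_P^n$$
has a solution $w$ with the same boundedness property, and $\omega_P+dd^cw$ is uniformly equivalent to $\omega_P$.

### 2.2. An integration lemma

Let $D$ be a reduced divisor on a projective manifold $N$ with Kähler form $\omega_N$. Let $F\ge0$ be a divisor supported in $D$. A function $v$ on $N\setminus D$ has *growth $F$* if $v+\log|s_F|^2+\epsilon\log|s_D|^2$ is bounded above for every $\epsilon>0$.

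**Lemma 2.1.** *Let $\xi$ be a Kähler form on $N\setminus D$ with $\int\omega_N\wedge\xi^{n-1}<\infty$. Let $v$ be locally Lipschitz with growth $F$. Suppose $\Box v\ge g$ weakly, where $g\in L^1_{\rm loc}$ has integrable negative part. Then*
$$\int g\,\xi^n\le n\int\Theta_F\wedge\xi^{n-1}.$$

*Proof.* The function $w=v+\log|s_F|^2+\epsilon\log|s_D|^2$ tends to $-\infty$ along $D$, and $\Box w\ge g-\operatorname{tr}_\xi(\Theta_F+\epsilon\Theta_D)$. Test this against the compactly supported function $\zeta_M=\min\{1,(w+M)_+\}$. Since $\zeta_M$ is a nondecreasing function of $w$, we get
$$\int\zeta_M\big(g-\operatorname{tr}_\xi(\Theta_F+\epsilon\Theta_D)\big)\xi^n\le0.$$
Let $M\to\infty$, then $\epsilon\to0$. ∎

### 2.3. The second Chern number

Choose a dlt modification $\nu:(X_1,\Delta_1)\to(X,\Delta)$ [Kl, Ch. 1]. Thus $K_{X_1}+\Delta_1=\nu^*L$, and all exceptional divisors have coefficient one.

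Outside a closed set of codimension at least three, $(X_1,\Delta_1)$ is a smooth orbifold with normal crossing boundary $\lfloor\Delta_1\rfloor$ [GT, §2]. Let $T_1$ be its logarithmic tangent bundle. For $m$ large and divisible, let $S\subset X$ be cut out by $n-2$ general members of $|mL|$. Then $S_1=\nu^{-1}S$ lies in the orbifold locus, and one sets
$$c_2(X,\Delta)\cdot L^{n-2}=m^{2-n}\int_{S_1}c_2(T_1).$$

Over the klt locus $\nu$ is small, so there it is an isomorphism outside codimension three in $X$. Hence $S_1\setminus\lfloor\Delta_1\rfloor$ is the klt locus $S_{\rm klt}$ of $(S,\Delta|_S)$. The normal bundle sequence and the logarithmic orbifold Gauss–Bonnet formula give
$$e_{\rm orb}(S_{\rm klt})=m^{n-2}\Big(c_2(X,\Delta)\cdot L^{n-2}+\big[(n-2)m+\tbinom{n-1}{2}m^2\big]L^n\Big).\tag{2.3}$$
In particular, the definition does not depend on $\nu$.

### 2.4. Minimal compactifications

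**Lemma 2.2.** *Let a complex manifold $M$ be Zariski open in two normal projective varieties $N_1,N_2$. Let $B_i$ be the reduced divisorial part of $N_i\setminus M$. If both $(N_i,B_i)$ are log canonical with $K_{N_i}+B_i$ ample, then the identity of $M$ extends to an isomorphism $N_1\cong N_2$.*

*Proof.* Take snc compactifications $(\bar M_i,\bar B_i)$ of $M$ dominating $N_i$. The holomorphic $m$-canonical forms $s$ on $M$ with $\int|s|^{2/m}<\infty$ are exactly the sections of $mK_{\bar M_i}+(m-1)\bar B_i$. For suitable large $m$ they define a birational map on both compactifications. So the identity of $M$ is birational and biholomorphic, hence algebraic.

The rings $\bigoplus_m H^0(m(K_{\bar M_i}+\bar B_i))$ therefore coincide. By log canonicity and ampleness, $N_i$ is the Proj of this ring. ∎

Let $\Gamma\subset\operatorname{Aut}\Omega$ be a lattice. By Margulis' arithmeticity theorem, it has a normal subgroup $\Gamma_0$ of finite index that is a product of irreducible lattices. Each factor is either neat arithmetic, or a torsion-free ball lattice whose parabolic elements are unipotent.

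The quotient $M_0=\Omega/\Gamma_0$ has a smooth toroidal compactification $(\bar M,\bar B)$ mapping onto its minimal compactification $M_0^*$. The divisor $K_{\bar M}+\bar B$ is the pullback of an ample $\mathbb Q$-divisor, and the logarithmic Chern numbers satisfy
$$c_2c_1^{n-2}=\gamma(\Omega)\,c_1^n.\tag{2.4}$$
For arithmetic factors these facts are in [AMRT, Mu1], and for ball factors in [Mo, De]. They pass to products.

The pair attached to $\Gamma$ is the crepant quotient of $M_0^*$, with its boundary divisor, by $\Gamma/\Gamma_0$. It therefore satisfies our standing assumptions, and its klt locus is $\Omega/\Gamma$.

**Proposition 2.3.** *If $(X,\Delta)$ is uniformized by $\Omega$, then it has an $\Omega$-tensor and $c_2(X,\Delta)\cdot L^{n-2}=\gamma(\Omega)L^n$. If $\Omega$ is of tube type, it also has a slope zero tensor.*

*Proof.* The preimage of $S_{\rm klt}$ in $M_0$ is an orbifold cover of degree $[\Gamma:\Gamma_0]$. Compare (2.3) with the same formula on $(\bar M,\bar B)$ and use (2.4). This gives the equality.

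The tensor $\sigma_\Omega$ is invariant under the full isotropy group. Now let $\Omega$ be of tube type, with factors of dimension $n_i$, rank $r_i$ and generic norm $N_i$. For divisible $m$, the tensor
$$\prod N_i(dz^{(i)})^{mn_i/r_i}\big/(dz_1\wedge\dots\wedge dz_n)^m$$
is $K$-invariant [CD1]. The product of its finitely many translates is invariant under the full isotropy group. In both cases we get an $\operatorname{Aut}\Omega$-invariant tensor field. It is parallel, hence holomorphic, and descends to the orbifold $\Omega/\Gamma$.

It remains to check regularity at general points of boundary divisors. These come only from cusps of one-dimensional factors of $M_0$. An invariant tensor has weight zero for the rotations of such a factor. So in the frame $\partial_w$ of the upper half-plane, its coefficients do not depend on $w$. This frame is a constant multiple of the logarithmic frame $z\partial_z$ at the cusp. ∎

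## 3. The Kähler–Einstein metric

The metric $\omega$ is that of Berman and Guenancia [BG]. We need a particular approximation of it, so we give the construction.

Let $\rho:Y\to X$ be a log resolution obtained by blowing up over $X\setminus X^\circ$, with exceptional divisors $F_l$. Let $B$ be the strict transform of $\lfloor\Delta\rfloor$, and $\Delta_Y$ that of the fractional part of $\Delta$. Then
$$K_Y+\Delta_Y+B+\sum a_lF_l=\rho^*L,\qquad a_l\le1.$$
Let $\mathcal Y$ be the orbifold $(Y,\Delta_Y)$. Put $D=B+\sum F_l$ and $\mathcal U=\mathcal Y\setminus D$. Thus $\mathcal U$ is the orbifold $X^\circ\setminus\lfloor\Delta\rfloor$, and $U=Y\setminus D^+$, where $D^+=D\cup\operatorname{Supp}\Delta_Y$.

Give $L$ a Fubini–Study metric, with curvature $\theta\ge0$ and class $\alpha=2\pi c_1(L)$. We use the same letters for their pullbacks. Every divisor $F$ whose image in $X$ has codimension at least two satisfies
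$$F\cdot\alpha^{n-1}=0.\tag{3.1}$$

Let $\mu$ be the adapted measure, given locally by $|s\wedge\bar s|^{1/m}/\|s\|^{2/m}$ for a generator $s$ of $mL$. There is a smooth orbifold volume form $dV$ on $\mathcal Y$ such that $\mu=\mu_0$, where
$$\mu_t=\frac{dV}{|s_B|^2\prod(|s_{F_l}|^2+t)^{a_l}}.$$

Fix a Kähler form $\omega_Y$ on $Y$. Any Kähler form on $Y$ becomes an orbifold Kähler form after adding $dd^c$ of a small multiple of $\sum_{m_i<\infty}|s_i|^{2/m_i}$, where the $s_i$ define the components of $\Delta_Y$. So for $0<t\le1$, §2.1 gives a solution on $\mathcal Y\setminus B$ of
$$\omega_t=\theta+t\omega_Y+dd^c\varphi_t,\qquad\omega_t^n=e^{\varphi_t}\mu_t.$$
For fixed $t$, the metric $\omega_t$ is equivalent to a Poincaré metric and has bounded curvature. Also $|d\varphi_t|_{\omega_t}$ is bounded, and $\varphi_t=-\sum_{B_i\subset B}\log\log^2|s_{B_i}|^2+O(1)$. The Ricci form is
$$\operatorname{Ric}\omega_t=-\omega_t+t\omega_Y+\sum a_l\Theta_{l,t},\tag{3.2}$$
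where, writing $s=s_{F_l}$,
$$\Theta_{l,t}=\Theta_{F_l}+dd^c\log(|s|^2+t)=\frac{t\,i\nabla s\wedge\overline{\nabla s}}{(|s|^2+t)^2}+\frac{t}{|s|^2+t}\Theta_{F_l}.$$

**Proposition 3.1.** *Along some sequence $t\to0$, the functions $\varphi_t$ converge in $C^\infty_{\rm loc}(\mathcal U)$ to a function $\varphi$ with the following properties.*

- *(a) $\omega=\theta+dd^c\varphi$ is an orbifold Kähler metric with $\omega^n=e^\varphi\mu$. In particular, $\operatorname{Ric}\omega=-\omega$.*
- *(b) For every $\epsilon>0$, one has $\epsilon\log|s_D|^2-C_\epsilon\le\varphi\le C$.*
- *(c) $\int_U\omega^p\wedge\omega_Y^{n-p}=\alpha^p\cdot[\omega_Y]^{n-p}$ for $0\le p\le n$.*
- *(d) $\int_U|\operatorname{Ric}\omega_t+\omega_t|_{\omega_t}\,\omega_t^n\to0$.*

*Proof.* The constants below are independent of $t$.

*Lower bound.* Choose an effective $\mathbb Q$-divisor $G$ with support $D$ such that $\rho^*L-G$ is ample. Choose its metric so that $\theta-\Theta_G>0$. For $0<\delta\le1$ there is a function
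$$\psi_\delta=\delta\log|s_G|^2+b_\delta-\sum_{D_i\subset D}\log\log^2(c_\delta|s_{D_i}|^2),$$
with $b_\delta$ smooth on $\mathcal Y$, such that $\hat\omega_\delta=\theta+dd^c\psi_\delta$ is a Poincaré metric on $\mathcal U$. Since $a_l\le1$,
$$e^{\psi_\delta}\mu_t\le C_\delta\,\hat\omega_\delta^n.\tag{3.3}$$
The function $\varphi_t-\psi_\delta$ tends to $+\infty$ along $D$. At its minimum $\omega_t\ge\hat\omega_\delta$, so (3.3) gives $\varphi_t\ge\psi_\delta-\log C_\delta$. This proves the lower bound in (b) for all $\varphi_t$.

*Upper bound.* The integrals $\int e^{\varphi_t}\mu_t$ are bounded. By Jensen's inequality, the mean of $\varphi_t$ on a fixed ball in $U$ is bounded above. The $\varphi_t$ extend to $(\theta+\omega_Y)$-psh functions on $Y$, so $\varphi_t-\sup\varphi_t$ is bounded in $L^1$. Hence $\sup\varphi_t\le C$.

*Second-order estimate.* We use Tsuji's barrier argument. Put $\hat\omega=\hat\omega_1$ and $w=\varphi_t-\psi_1$. The lower bound gives $w\ge-c\log|s_D|^2-C$ with $c>0$. By (3.2),
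$$\operatorname{tr}_{\hat\omega}\operatorname{Ric}\omega_t\le C(1+\log^2|s_D|^2)\le C'e^w.$$
Let $A\ge0$ bound the bisectional curvature of $\hat\omega$. The Aubin–Yau inequality, together with $\Box w\le n-\operatorname{tr}_{\omega_t}\hat\omega$, shows that $\Phi=\log\operatorname{tr}_{\hat\omega}\omega_t-(A+1)w$ satisfies
$$\Box\Phi\ge\operatorname{tr}_{\omega_t}\hat\omega-\frac{C'e^w}{\operatorname{tr}_{\hat\omega}\omega_t}-n(A+1).$$
The function $\Phi$ tends to $-\infty$ along $D$. At its maximum, either $\operatorname{tr}_{\hat\omega}\omega_t\le e^w$ or $\operatorname{tr}_{\omega_t}\hat\omega\le C$. In the second case, (3.3) gives $\operatorname{tr}_{\hat\omega}\omega_t\le C\omega_t^n/\hat\omega^n\le Ce^w$. Thus $\Phi\le C$ in both cases. The Evans–Krylov and Schauder estimates now give a convergent sequence, and (a) and (b) follow.

*Proof of (c).* Fatou's lemma gives "$\le$". By (b), $\varphi-\psi_\delta\to+\infty$ along $D$. So a regularized maximum of $\varphi$ and $\psi_\delta+M$ differs from $\varphi$ only on a compact set, and has the same mixed masses by Stokes' theorem. As $M\to\infty$, it equals $\psi_\delta+M$ on sets exhausting $\mathcal U$. Therefore
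$$\int\omega^p\wedge\omega_Y^{n-p}\ge\int\hat\omega_\delta^p\wedge\omega_Y^{n-p}=(\alpha-2\pi\delta G)^p\cdot[\omega_Y]^{n-p}.$$
Let $\delta\to0$.

*Proof of (d).* Put $e_{l,t}=t/(|s_{F_l}|^2+t)$. Since $\Theta_{l,t}+Ce_{l,t}\omega_Y\ge0$,
$$\int|\Theta_{l,t}|\,\omega_t^n\le2\pi n\,F_l\cdot(\alpha+t[\omega_Y])^{n-1}+2Cn\int e_{l,t}\,\omega_Y\wedge\omega_t^{n-1}.$$
The first term tends to zero by (3.1). By (c), the measures $\omega_Y\wedge\omega_t^{n-1}$ lose no mass to $D$ in the limit. Since $e_{l,t}\le1$ and $e_{l,t}\to0$ locally uniformly off $D$, the second term also tends to zero. The term $t\omega_Y$ in (3.2) contributes $O(t)$. ∎

## 4. Proof of Theorem D(1)

Let $\tau$ be a section of $T^{\otimes p}\otimes T^{*\otimes p}$. It is a section of a reflexive sheaf on $X$, hence algebraic. As a tensor of $T_{\mathcal Y}(-\log B)$, it has poles only along the $F_l$.

The metric $\omega_t$ is comparable to a smooth metric on this bundle, up to powers of $|\log|s_B||$. So $\log(1+|\tau|_{\omega_t}^2)$ has growth $F$, for an exceptional divisor $F$ independent of $t$.

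The identity of $T$ acts as zero on $T^{\otimes p}\otimes T^{*\otimes p}$. The mean curvature of this bundle is therefore bounded by $C|\operatorname{Ric}\omega_t+\omega_t|$. By (2.2) and Lemma 2.1 on $Y\setminus D^+$,
$$\int_U\frac{|\nabla\tau|^2}{(1+|\tau|^2)^2}\,\omega_t^n\le C\int_U|\operatorname{Ric}\omega_t+\omega_t|\,\omega_t^n+2\pi n\,F\cdot(\alpha+t[\omega_Y])^{n-1}.$$
The right side tends to zero. By local smooth convergence, $\nabla\tau=0$ for $\omega$. ∎

## 5. Proof of Theorem D(2)

We compare two sequences of metrics on one vector bundle. The first converges to the Kähler–Einstein metric. The second consists of smooth metrics whose curvature energy converges to the required Chern number. We show that their connections become close after a change of gauge.

### 5.1. A smooth model

Apply Mumford's global cover construction [Mu2, §2; GT, §2] to $\mathcal Y$ and to the orbifold locus of $(X_1,\Delta_1)$. On the resulting finite covers, the orbifold bundles pull back to vector bundles. Compactify, dominate both covers, extend the bundles coherently, and blow up. We obtain a projective manifold $Z$, a generically finite map $q:Z\to Y$, a compatible map $Z\to X_1$, and two vector bundles:

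- $E'$, the pullback of $T_{\mathcal Y}(-\log B)$;
- $E$, which is the pullback of $T_1$ over the orbifold locus of $X_1$.

The two bundles are identified over the complement of a codimension-two subset of $X$. So this identification and its inverse have poles only on divisors satisfying (3.1). Restricting to general complete intersections gives $c_1(E)\cdot L^{n-1}=-\deg q\cdot L^n$ and
$$(2c_2(E)-c_1(E)^2)\cdot L^{n-2}=\deg q\,\big(2c_2(X,\Delta)\cdot L^{n-2}-L^n\big).\tag{5.1}$$

We may assume that there is an snc divisor $D_Z$ such that $Z^*=Z\setminus D_Z$ is étale over $U$, and $E=E'=T_Z$ on $Z^*$. We are free to blow up $Z$ further and enlarge $D_Z$. Fix a Kähler form $\omega_Z$, and let $k$ be the metric on $E|_{Z^*}$ induced by $\omega$.

**Lemma 5.1.** *There are Kähler forms $\xi_j$ on $Z$ and Hermitian metrics $k_j$ on $E|_{Z^*}$ such that:*

- *(a) $[\xi_j]=\alpha+t_jq^*[\omega_Y]+\epsilon_j[\omega_Z]$, with positive $t_j,\epsilon_j\to0$;*
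- *(b) $\xi_j\to q^*\omega$ and $k_j\to k$ in $C^\infty_{\rm loc}(Z^*)$;*
- *(c) $\int_{Z^*}|\mathcal K_{k_j}+1|\,\xi_j^n\to0$, where mean curvature is taken with respect to $\xi_j$;*
- *(d) for every smooth metric $h$ on $E$, the function $|\log(k_j^{-1}h)|$ has growth $F$, where $F$ is a fixed divisor with $F\cdot\alpha^{n-1}=0$.*

*Proof.* Let $k_t$ be induced by $\omega_t$. It satisfies (d), by the comparison of $E$ with $E'$.

Let $\omega_P=\omega_Z+dd^cp$ be a Poincaré metric on $Z^*$. Then $p\to-\infty$ along $D_Z$, and $|dp|_{\omega_P}$ is bounded. Poincaré growth is preserved by pullback, so $q^*\omega_t\le C_t\omega_P$. Consequently $d(q^*\varphi_t)$ and $\Theta(k_t)$ are bounded with respect to $\omega_P$ and $k_t$.

Let $\chi$ be a regularization of $\max\{\cdot,-M\}$ with $0\le\chi'\le1$ and $0\le\chi''\le C$. Put $v=q^*\varphi_t+\epsilon p$ and $\eta=\theta+tq^*\omega_Y+\epsilon\omega_Z$. Since $v\to-\infty$ along $D_Z$, the form
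$$\xi=\eta+dd^c\chi(v)=(1-\chi')\eta+\chi'\,(q^*\omega_t+\epsilon\omega_P)+\chi''\,i\partial v\wedge\bar\partial v$$
is smooth and Kähler on $Z$. It is bounded by $C_t\omega_P$, uniformly in $M$ and in $\epsilon\le1$. It converges locally smoothly on $Z^*$ to $q^*\omega_t$ as $M\to\infty$ and $\epsilon\to0$.

The integrand in (c) is the norm of $n\Theta(k_t)\wedge\xi^{n-1}+\xi^n$, so it is bounded by $C_t\omega_P^n$. By dominated convergence, its integral tends to $\deg q$ times the integral in Proposition 3.1(d). Take a diagonal sequence. ∎

### 5.2. Smooth comparison metrics

**Lemma 5.2.** *After blowing up $Z$ and applying Lemma 5.1 on the new model, there are smooth metrics $h_j$ on $E$ with $\sup_Z|\mathcal K_{h_j}+1|\to0$.*

*Proof.* Normalize slopes by
$$\operatorname{sl}_\beta(\mathcal F)=\frac{2\pi n\,c_1(\mathcal F)\cdot\beta^{n-1}}{\operatorname{rk}\mathcal F\cdot\beta^n},$$
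so that $\operatorname{sl}_\alpha(E)=-1$.

First we show that $E$ is $\alpha$-semistable (compare [GT]). A subsheaf $\mathcal F$ of rank $r$ gives a nonzero section $\tau$ of $\Lambda^rE\otimes(\det\mathcal F)^{-1}$. Give $E$ the metric $k_j$, and give $\det\mathcal F$ a smooth metric of constant $\xi_j$-mean curvature. Apply (2.2) and Lemma 2.1 to $c\tau$, and let $c\to\infty$. This gives
$$r\big(\operatorname{sl}_{[\xi_j]}(\mathcal F)+1\big)[\xi_j]^n\le C\int|\mathcal K_{k_j}+1|\,\xi_j^n+C\,F\cdot[\xi_j]^{n-1}.$$
The right side tends to zero, so $\operatorname{sl}_\alpha(\mathcal F)\le-1$.

Take a filtration of $E$ whose quotients are torsion-free and $\alpha$-stable of slope $-1$. After blowing up $Z$, it becomes a filtration by subbundles. The quotients remain stable of slope $-1$, because the new divisors satisfy (3.1).

Each quotient $Q$ is $[\xi_j]$-stable for large $j$. Indeed, the $\alpha$-slopes of its subsheaves of smaller rank lie in a discrete set, so they are at most $-1-c$ for some $c>0$. The difference $[\xi_j]^{n-1}-\alpha^{n-1}$ is a combination of fixed products of nef classes, with nonnegative coefficients tending to zero. Against each such product, the degrees of subsheaves of $Q$ are bounded above.

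By Uhlenbeck–Yau [UY], each $Q$ has a Hermitian–Einstein metric for $\xi_j$, and its constant tends to $-1$. Choose a smooth splitting of the filtration. Rescale the summands by successive large constants so that the second fundamental forms are arbitrarily small in $C^1$. This gives $h_j$. ∎

By (2.1) and (5.1),
$$\lim_j\int_Z|\Theta(h_j)|^2\xi_j^n=(2\pi)^n\deg q\,\Big(nL^n+n(n-1)\big(2c_2(X,\Delta)\cdot L^{n-2}-L^n\big)\Big).$$
So Theorem D(2) follows from the next proposition.

### 5.3. Lower semicontinuity

**Proposition 5.3.** $\displaystyle\int_{Z^*}|\Theta(k)|^2\,q^*\omega^n\le\liminf_j\int_Z|\Theta(h_j)|^2\,\xi_j^n.$

*Proof.* Put $H=k_j^{-1}h_j$ and $P=\partial^{k_j}H$. Let $e^{\lambda_1}\le\dots\le e^{\lambda_n}$ be the eigenvalues of $H$. The functions $\lambda_a$ are locally Lipschitz. At each point we compute in a $k_j$-unitary eigenbasis.

*Step 1: an estimate uniform in the scale of $h_j$.* For $\ell\in\mathbb R$, embed $E$ diagonally in $(E,k_j)\oplus(E,e^{-\ell}h_j)$. The two Chern connections differ by $H^{-1}P$. So the second fundamental form $\beta_\ell$ of the diagonal satisfies
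$$|\beta_\ell|^2=\sum_{a,b}\frac{e^{-\ell-\lambda_a}|P_{ab}|^2}{(1+e^{\lambda_a-\ell})(1+e^{\lambda_b-\ell})}.\tag{5.2}$$
The induced metric on the diagonal is $k_j+e^{-\ell}h_j$. The trace of the Gauss–Codazzi equation gives
$$\Box\log\det(1+e^{-\ell}H)\ge|\beta_\ell|^2-C|\mathcal K_{k_j}+1|_{k_j}-C|\mathcal K_{h_j}+1|_{h_j},$$
where $C$ depends only on $n$. The function $\log\det(1+e^{-\ell}H)$ has growth $nF$ for every $\ell$. Lemmas 2.1, 5.1 and 5.2 therefore give
$$\sup_{\ell\in\mathbb R}\int_{Z^*}|\beta_\ell|^2\,\xi_j^n\longrightarrow0.\tag{5.3}$$

*Step 2: pointwise consequences.* The map $g=H^{1/2}$ is an isometry $(E,h_j)\to(E,k_j)$. Write $g\nabla^{h_j}g^{-1}=\nabla^{k_j}+A_j$. The form $A_j$ is skew-Hermitian, and its $(1,0)$-part is $g^{-1}\partial^{k_j}g$. Hence
$$|(A_j^{1,0})_{ab}|^2=\frac{e^{-\lambda_a}|P_{ab}|^2}{(e^{\lambda_a/2}+e^{\lambda_b/2})^2}.$$
Comparison with (5.2) shows that
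$$|(A_j^{1,0})_{ab}|^2\le C|\beta_\ell|^2\quad\text{wherever }|\max(\lambda_a,\lambda_b)-\ell|\le1.\tag{5.4}$$
A directional derivative of $e^{\lambda_a}$, where it exists, is an eigenvalue of the compression of the corresponding derivative of $H$ to the $e^{\lambda_a}$-eigenspace. So (5.2) also gives
$$|d\lambda_a|^2\le C|\beta_\ell|^2\quad\text{almost everywhere on }\{|\lambda_a-\ell|\le1\}.\tag{5.5}$$

*Step 3: cut-off functions.* Fix a connected smooth domain $O\Subset Z^*$. Let $\ell_a$ be a median of $\lambda_a$ on $O$; it depends on $j$. Let $f_a$ be $\lambda_a-\ell_a$ truncated to $[-1,1]$. By (5.3), (5.5) and the Poincaré inequality, $f_a\to0$ in $W^{1,2}(O)$.

Put $\zeta_j=(1-\sum_a|f_a|)_+$. Then $0\le\zeta_j\le1$ and $\zeta_j\to1$ in $W^{1,2}(O)$. On $\{\zeta_j>0\}$ we have $|\lambda_a-\ell_a|<1$ for all $a$. By (5.3) and (5.4),
$$\int_{\{\zeta_j>0\}}|A_j|^2\xi_j^n\le C\sum_a\int|\beta_{\ell_a}|^2\xi_j^n\longrightarrow0.\tag{5.6}$$

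*Step 4: passage to the limit.* We have
$$g\,\Theta(h_j)\,g^{-1}-\Theta(k_j)=i\,(d^{k_j}A_j+A_j\wedge A_j).$$
Pair this with $\zeta_j\Phi$, where $\Phi$ is a smooth $\operatorname{End}E$-valued two-form with compact support in $O$. Integrate the first term by parts. Since $d\zeta_j=0$ almost everywhere on $\{\zeta_j=0\}$, both terms tend to zero by (5.6). Lemma 5.1(b) now gives
$$|\langle\Theta(k),\Phi\rangle_{L^2}|\le\liminf_j\|\Theta(h_j)\|_{L^2}\,\|\Phi\|_{L^2}.$$
As $\Phi$ and $O$ are arbitrary, the proposition follows. ∎

**Remark 5.4.** This section used only that $(X_1,\Delta_1)$ is a crepant dlt model with standard coefficients. So D(2) also holds with $c_2$ computed on any such model.

## 6. Local symmetry

We follow the holonomy method of [CD1, CD2]. It is local and needs no completeness. Let $H$ now denote the restricted holonomy group of $(U,\omega)$ at a point $x$. It is compact and connected. Give $\Omega$ its invariant metric $\omega_\Omega$ with $\operatorname{Ric}\omega_\Omega=-\omega_\Omega$, and let $R_\Omega$ be its curvature.

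**Proposition 6.1.** *Suppose that $(X,\Delta)$ has an $\Omega$-tensor. Then $c_2(X,\Delta)\cdot L^{n-2}\ge\gamma(\Omega)L^n$. If equality holds, or if $\Omega$ has no ball factor of dimension at least two, then $\omega$ is locally holomorphically isometric to $\Omega$.*

*Proof.* By D(1), $H$ normalizes $\mathfrak k_{\mathbb C}$ under the given identification $T_x\cong V$. The centralizer of $K_{\mathbb C}$ consists of the scalars on the irreducible factors, so it lies in $K_{\mathbb C}$. Since $K_{\mathbb C}$ is reductive, it is therefore the identity component of its normalizer.

After conjugation we may assume $H\subset K$. The two Hermitian metrics on $V$ are $H$-invariant, so they are related by an $H$-equivariant linear map. We may thus also assume that $T_x\cong V$ is an isometry.

By parallel transport, $R_\Omega$ defines a parallel tensor on the universal cover of $U$. At each point, $W=R-R_\Omega$ is a Ricci-flat algebraic curvature tensor with values in $\mathfrak k$. Its $K$-average $W^K$ is invariant and has values in $\mathfrak k$. By Cartan's construction, $W^K$ is the curvature tensor of a Riemannian symmetric space. A Ricci-flat symmetric space is flat, so $W^K=0$. It follows that $W\perp R_\Omega$, and
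$$|R|^2=|R_\Omega|^2+|W|^2.$$

Formula (2.1) on the compact dual gives $|R_\Omega|^2=n+n(n-1)(2\gamma(\Omega)-1)$. Also $\int_U\omega^n=(2\pi)^nL^n$, by Proposition 3.1(c). So D(2) becomes
$$\frac1{(2\pi)^n}\int_U|W|^2\omega^n\le2n(n-1)\big(c_2(X,\Delta)\cdot L^{n-2}-\gamma(\Omega)L^n\big).$$
This proves the inequality, and equality forces $W=0$.

Now suppose that $\Omega$ has no ball factor of dimension at least two. Write $V=\bigoplus V_i$ and $K=\prod K_i$ according to the irreducible factors. The Bianchi identity gives $W=\bigoplus W_i$, where $W_i$ is a curvature tensor on $V_i$ with values in $\mathfrak k_i$.

If the factor has rank at least two, then $K_i$ is irreducible and not transitive on the unit sphere. Simons' theorem on holonomy systems [Si] then says that $W_i$ is $K_i$-invariant. For a disc factor, invariance is automatic. Hence $W=W^K=0$.

In both cases $R=R_\Omega$ is parallel, and Cartan's theorem gives the local isometry. ∎

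**Proposition 6.2.** *If $(X,\Delta)$ has a slope zero tensor, then $\omega$ is locally holomorphically isometric to a domain of tube type.*

*Proof.* The tensor is parallel by D(1). Write $T_x=\bigoplus V_i$ and $H=\prod H_i$ for the local de Rham decomposition, and put $n_i=\dim V_i$. No factor is Ricci-flat. By Berger's theorem [Be, Ch. 10], either $H_i=U(n_i)$, or the factor is Hermitian symmetric with connected isotropy group $H_i$.

Each $H_i$ contains the unit scalars on $V_i$. So the polynomial defined by the tensor at $x$ has degree $mn_i$ in the variables of $V_i$. Specializing the other variables gives a nonconstant $H_i$-semi-invariant polynomial on $V_i$.

For $H_i=U(n_i)$ this forces $n_i=1$, and the factor is a disc. In the symmetric case, the theorem of Korányi and Vági [KV; CD1, §2] says that such a polynomial exists only for tube type. The conclusion holds on all of $U$ because $\omega$ is real analytic. ∎

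## 7. Proof of Theorem D(3)

Realize $\Omega\subset\mathbb C^n$ as the unit ball of a norm. Let $\kappa$ be the logarithm of its Bergman kernel, so that $\omega_\Omega=dd^c\kappa$. Let $d(z)$ be the Euclidean distance to $\partial\Omega$. We use the standard estimates
$$\kappa\ge-2\log d-C,\qquad c\,\omega_{\rm euc}\le\omega_\Omega\le Cd^{-2}\omega_{\rm euc}.\tag{7.1}$$
The first holds on every bounded convex domain. The second holds because $\omega_\Omega$ is equivalent to the Kobayashi metric.

### Step 1. A finite cover with smooth klt locus

The metric $\omega$ is smooth in the charts of $\mathcal U$, so $\mathcal U$ is an orbifold modelled on $(\operatorname{Aut}\Omega,\Omega)$. Its monodromy group is finitely generated and linear, and the local isotropy groups inject into it. By Selberg's lemma, some finite Galois orbifold cover $U'\to\mathcal U$ is a manifold with torsion-free monodromy group.

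Extend this cover to a finite Galois cover $p:X'\to X$ with $X'$ normal. Then $K_{X'}+\Delta'=p^*L$, where $\Delta'$ is the reduced preimage of $\lfloor\Delta\rfloor$, and $(X',\Delta')$ is log canonical. Let $M$ be its klt locus, which is the preimage of the klt locus of $(X,\Delta)$. The set $M\setminus U'$ has codimension at least two.

We show that $M$ is smooth, along the lines of [GKPT]. By Braun's theorem [Br], each point of $M$ has a neighbourhood $N$ with $\pi_1(N_{\rm reg})$ finite. This group equals $\pi_1(N\cap U')$. Its monodromy is therefore trivial, and the developing map is single-valued on $N\cap U'$.

By normality, the developing map extends to $N$. By the maximum principle, its image lies in $\Omega$. Its differential trivializes the reflexive sheaf $T_N$. A klt space with locally free tangent sheaf is smooth [GKKP, Thm. 6.1]. The Jacobian has no zeros outside codimension two, so it has no zeros at all.

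Thus $M$ is smooth, and $\omega$ extends to a locally symmetric metric on it. Let $f:\widetilde M\to\Omega$ be the developing map. The equation $\omega^n=e^\varphi p^*\mu$ shows that $\varphi$ extends smoothly to $M$, where $\omega=\theta+dd^c\varphi$.

### Step 2. The function $-\varphi$ is an exhaustion of $M$

Extend $\varphi$ to a $\theta$-psh function on $Y$. Let $D_i$ be a divisor of coefficient one, that is, a component of $B$ or an $F_l$ with $a_l=1$. Near a general point, write $D_i=\{z_1=0\}$. Let $\phi$ be $\varphi$ plus a local potential of $\theta$.

Finiteness of the volume gives $\int e^\phi|z_1|^{-2}<\infty$. The submean inequality for $e^\phi$ on the circles $|z_1|=\text{const}$ then forces $\phi(0,z')=-\infty$ for almost every $z'$. Hence $\varphi\equiv-\infty$ on $D_i$.

The fibres of $\rho$ are compact and connected, and $\varphi$ is psh on them, hence constant. So $\varphi=-\infty$ on the whole preimage of the non-klt locus. By upper semicontinuity, $\varphi\to-\infty$ at infinity in $M$.

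### Step 3. Pseudoconvexity of the developing map

For $g\in\operatorname{Aut}\Omega$, regard $gf:\widetilde M\to\mathbb C^n$ as a Riemann domain. Let $\delta_g(x)$ be its boundary distance: the largest radius of a Euclidean ball about $gf(x)$ over which $gf$ has a section through $x$.

**Claim.** *The function $-\log\delta_g$ is plurisubharmonic.*

The function $\Psi=\kappa\circ gf-\varphi$ satisfies $dd^c\Psi=\theta\ge0$. Both of its summands are bounded below. So a sublevel set of $\Psi$ maps into a compact subset of $\Omega$ and, by Step 2, into a compact subset of $M$. Since $gf$ is a local isometry, $\delta_g$ has a positive lower bound on each sublevel set.

Now the usual proof of Oka's lemma applies. Let $\lambda$ be a closed holomorphic disc in $\widetilde M$, and let $P$ be a polynomial with $\delta_g\circ\lambda\ge|e^{-P}|$ on the boundary circle. For $a\in\mathbb C^n$ with $|a|<1$, lift the discs
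$$gf\circ\lambda+s\,a\,e^{-P},\qquad0\le s\le1,$$
continuously, starting from $\lambda$. Their boundary circles lift for all $s$ and stay in a compact set. By the maximum principle, $\Psi$ is uniformly bounded on the lifted discs. So $\delta_g$ is bounded below on them, and the lifting continues to $s=1$. Therefore $\delta_g\circ\lambda\ge|e^{-P}|$ on the whole disc. This proves the claim.

### Step 4. An invariant measure of incompleteness

Let $r(x)$ be the minimum of $1$ and the infimum of the lengths of divergent paths in $M$ starting at $x$. This is a positive Lipschitz function. If $\inf r>0$, then $M$ is complete.

Every path in $\Omega$ that starts at $gf(x)$ and has length less than $r(x)$ lifts to $\widetilde M$. Conversely, the lift of a divergent path must leave the lifted ball of radius $\delta_g(x)/2$. With (7.1), these two facts give
$$c\,d(gf(x))\,r(x)\le\delta_g(x)\le C\,r(x).\tag{7.2}$$
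Define
$$u_g=-\log\delta_g-\kappa\circ gf,\qquad u=\sup_{g\in\operatorname{Aut}\Omega}u_g.$$
By (7.1) and (7.2), we have $u_g\le-\log r-\frac12\kappa\circ gf+C$. Choosing $g$ with $gf(x)=0$ gives $u(x)\ge-\log r(x)-C$. Hence
$$|u+\log r|\le C.\tag{7.3}$$
Moreover, the supremum at $x$ may be restricted to those $g$ for which $gf(x)$ lies in a fixed compact set $Q\subset\Omega$.

Each $\delta_g$ is locally $1$-Lipschitz in the coordinate $gf$. So $u$ is locally the supremum of a uniformly Lipschitz family, and is locally Lipschitz. Step 3 gives
$$dd^cu\ge-\omega.\tag{7.4}$$
Every holomorphic isometry of $\widetilde M$ changes $f$ by an element of $\operatorname{Aut}\Omega$, and so preserves $u$. Thus $u$ descends to $M$, and further to $U$.

We also have
$$|du|\ge c\,e^u-C\quad\text{almost everywhere.}\tag{7.5}$$
To see this, take $g$ with $gf(x)\in Q$. There is a closed segment from $gf(x)$, of Euclidean length $\delta_g(x)$, that does not lift. Let $x_s$ be the lift of its point at distance $s<\delta_g(x)$. Then $\delta_g(x_s)\le\delta_g(x)-s$. For small $s$, uniformly in $g$, it follows that
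$$\operatorname{dist}(x,x_s)\le Cs,\qquad u(x_s)\ge u_g(x)+s\big(c/r(x)-C\big).$$
Take the supremum over $g$, and let $s\to0$ at a point where $u$ is differentiable. Together with (7.3), this proves (7.5).

### Step 5. The bound $u\le C-\varphi$

By (7.4), $u+\varphi$ is $\theta$-psh on $M$. We first bound it near a general point of $\Delta'$.

There $M$ is a product $\mathbb D^*\times\mathbb D^{n-1}$, with $\Delta'=\{z_1=0\}$. Let $\omega_P$ be its complete product Poincaré metric. The Schwarz lemma for the developing map gives $\omega\le C\omega_P$. On a smaller polydisc, Proposition 3.1(b) gives $\omega^n\ge c_\epsilon|z_1|^\epsilon\omega_P^n$. Hence $\omega\ge c_\epsilon|z_1|^\epsilon\omega_P$ for every $\epsilon>0$.

A divergent path from $z$ must change $z_1$ by $|z_1|/2$, or change the other coordinates by a fixed amount. This requires $\omega_P$-length at least $c/|\log|z_1||$. So $r(z)\ge c_\epsilon|z_1|^\epsilon$, and by (7.3),
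$$u+\varphi\le-\epsilon\log|z_1|+C_\epsilon\quad\text{for every }\epsilon>0.$$
The maximum principle on punctured discs now shows that $u+\varphi$ is locally bounded above. It therefore extends across this part of $\Delta'$.

The rest of $X'\setminus M$ has codimension at least two. On a normal space, psh functions extend across such sets [GR]. Since $X'$ is compact, $u+\varphi\le C$.

### Step 6. Completeness

Fix $b>0$. Let $\chi$ be the convex function that vanishes for $s\le b$ and has $\chi'(s)=1-e^{b-s}$ for $s\ge b$. By Step 5 and Proposition 3.1(b), the function $\chi(u)$ on $U=Y\setminus D^+$ has growth $0$. By (7.4), it satisfies weakly
$$\Box\chi(u)\ge\mathbf 1_{\{u>b\}}\big(e^{b-u}|\partial u|^2-n\big).$$
The volume is finite, so Lemma 2.1 gives
$$\int_{\{u>b\}}\big(e^{b-u}|\partial u|^2-n\big)\,\omega^n\le0.$$
For large $b$, (7.5) shows that the integrand is at least $ce^{2b}-n>0$. So the open set $\{u>b\}$ is empty. By (7.3), $\inf r>0$, and $M$ is complete.

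### Step 7. Identification of the pair

The local isometry $f$ is now a covering, hence an isomorphism. So $M=\Omega/\Gamma'$, where $\Gamma'$ is torsion-free. It is a lattice because the volume is finite.

The lifts of $\operatorname{Gal}(X'/X)$ to $\Omega$ form a lattice $\Gamma$ containing $\Gamma'$. By Lemma 2.2 and §2.4, $X'$ is the minimal compactification of $\Omega/\Gamma'$, equivariantly for $\Gamma/\Gamma'$. Taking quotients and using $K_{X'}+\Delta'=p^*(K_X+\Delta)$ identifies $(X,\Delta)$ with the pair attached to $\Gamma$. ∎

## 8. Conclusion

**Proof of Theorems A, B and C.** Necessity is Proposition 2.3. The inequality is Proposition 6.1. Sufficiency follows from Propositions 6.1 and 6.2 together with D(3). For A(3), Proposition 6.1 and D(3) give uniformization, and Proposition 2.3 then gives equality. Theorem B is the case $\Omega=\mathbb B^n$, where $\gamma(\Omega)=n/(2(n+1))$. ∎

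For a stable variety (semi-log canonical with ample canonical divisor), define the Chern numbers by summing over the components of the normalization, each with its conductor as boundary.

**Corollary 8.1.** *A connected stable variety of dimension $n\ge2$ with equality in the Miyaoka–Yau inequality is normal, and is the minimal compactification of a ball quotient.*

*Proof.* By Theorem B, each normalized component attains equality and is uniformized by the ball. Its boundary is a finite set, so the conductor divisor is zero. A demi-normal variety with zero conductor is normal. ∎

**Corollary 8.2.** *Let $B$ be an snc divisor on a projective manifold $N$ of dimension $n\ge2$. Suppose that $K_N+B$ is semiample, big, and positive on every curve not contained in $B$. If*
$$2(n+1)\,c_2(T_N(-\log B))\cdot(K_N+B)^{n-2}=n\,(K_N+B)^n,$$
*then $N\setminus B$ is the quotient of $\mathbb B^n$ by a torsion-free lattice.*

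*Proof.* The morphism to the log canonical model is crepant. It has connected fibres and contracts only curves in $B$, so it identifies $N\setminus B$ with the klt locus. By Remark 5.4, the proof of Proposition 6.1 applies with $c_2$ computed on $(N,B)$. So the model is uniformized by the ball. There is no branch divisor and the quotient is smooth, so the action is free by purity of the branch locus. ∎

A statement of this kind for nef $K_N+B$ appears in [Y2]; Cadorel [Ca, §1.1] points out a difficulty in its completeness argument. The log abundance theorem announced in [OA] would allow "nef" in place of "semiample" in Corollary 8.2. Nothing in this paper depends on it.

## References

[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth Compactifications of Locally Symmetric Varieties*, 2nd ed., Cambridge, 2010.

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[BG] R. Berman, H. Guenancia, Kähler–Einstein metrics on stable varieties and log canonical pairs, *Geom. Funct. Anal.* 24 (2014).

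[Br] L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, *Invent. Math.* 226 (2021).

[Ca] B. Cadorel, Uniformization of varieties with log-canonical singularities, arXiv:2408.17120.

[CCP] C. Chowdhury, M. Costantini, A. Patel, A characterization of ball quotient stacks, arXiv:2608.04688.

[CD1] F. Catanese, A. J. Di Scala, A characterization of varieties whose universal cover is the polydisk or a tube domain, *Math. Ann.* 356 (2013).

[CD2] F. Catanese, A. J. Di Scala, A characterization of varieties whose universal cover is a bounded symmetric domain without ball factors, *Adv. Math.* 257 (2014).

[CF] F. Catanese, M. Franciosi, Mok tensors and orbifold quotients of bounded symmetric domains without ball factors, arXiv:2602.01980.

[CGG] B. Claudon, P. Graf, H. Guenancia, Equality in the Miyaoka–Yau inequality and uniformization of non-positively curved klt pairs, *C. R. Math.* 362 (2024).

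[CY] S.-Y. Cheng, S.-T. Yau, On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation, *Comm. Pure Appl. Math.* 33 (1980).

[De] Y. Deng, A characterization of complex quasi-projective manifolds uniformized by unit balls (with an appendix written jointly with B. Cadorel), *Math. Ann.* 384 (2022).

[FS] X. Fu, J. Song, Twisted Kähler–Einstein metrics and orbifold fundamental groups for log canonical pair, arXiv:2612.04996.

[GGK] D. Greb, H. Guenancia, S. Kebekus, Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups, *Geom. Topol.* 23 (2019).

[GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, Differential forms on log canonical spaces, *Publ. Math. IHÉS* 114 (2011).

[GKPT] D. Greb, S. Kebekus, T. Peternell, B. Taji, The Miyaoka–Yau inequality and uniformisation of canonical models, *Ann. Sci. ÉNS* 52 (2019); Harmonic metrics on Higgs sheaves and uniformization of varieties of general type, *Math. Ann.* 378 (2020).

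[GP1] P. Graf, A. Patel, Semispecial tensors and quotients of the polydisc, arXiv:2505.03904.

[GP2] P. Graf, A. Patel, Slope zero tensors, uniformizing variations of Hodge structure and quotients of tube domains, arXiv:2510.15039.

[GR] H. Grauert, R. Remmert, Plurisubharmonische Funktionen in komplexen Räumen, *Math. Z.* 65 (1956).

[GT] H. Guenancia, B. Taji, Orbifold stability and Miyaoka–Yau inequality for minimal pairs, *Geom. Topol.* 26 (2022).

[Gu] H. Guenancia, Semistability of the tangent sheaf of singular varieties, *Algebr. Geom.* 3 (2016).

[Kl] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.

[KNS] R. Kobayashi, S. Nakamura, F. Sakai, A numerical characterization of ball quotients for normal surfaces with branch loci, *Proc. Japan Acad. Ser. A* 65 (1989).

[Ko] R. Kobayashi, Kähler–Einstein metric on an open algebraic manifold, *Osaka J. Math.* 21 (1984).

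[KV] A. Korányi, S. Vági, Rational inner functions on bounded symmetric domains, *Trans. Amer. Math. Soc.* 254 (1979).

[Mo] N. Mok, Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume, in *Perspectives in Analysis, Geometry, and Topology*, Birkhäuser, 2012.

[Mu1] D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, *Invent. Math.* 42 (1977).

[Mu2] D. Mumford, Towards an enumerative geometry of the moduli space of curves, in *Arithmetic and Geometry II*, Birkhäuser, 1983.

[OA] OpenAI, Log abundance in characteristic zero, preprint, 2026, github.com/openai/math.

[Si] J. Simons, On the transitivity of holonomy systems, *Ann. of Math.* 76 (1962).

[Sp] C. Simpson, Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization, *J. Amer. Math. Soc.* 1 (1988).

[TY] G. Tian, S.-T. Yau, Existence of Kähler–Einstein metrics on complete Kähler manifolds and their applications to algebraic geometry, in *Mathematical Aspects of String Theory*, World Scientific, 1987.

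[UY] K. Uhlenbeck, S.-T. Yau, On the existence of Hermitian–Yang–Mills connections in stable vector bundles, *Comm. Pure Appl. Math.* 39 (1986).

[Y1] S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry, *Proc. Nat. Acad. Sci. USA* 74 (1977).

[Y2] S.-T. Yau, A splitting theorem and an algebraic geometric characterization of locally Hermitian symmetric spaces, *Comm. Anal. Geom.* 1 (1993).
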